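# Ramsey's theorem for pairs, nonstandard compactness, and their first-order strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much arithmetic follows from Ramsey's theorem for pairs $\mathsf{RT}^2_2$, in Reverse Mathematics and in Nonstandard Analysis.

**(T.1)** We prove that $\mathsf{WKL}_0+\mathsf{RT}^2_2$ is $\Pi^1_1$-conservative over $\mathsf{RCA}_0+\mathsf{B}\Sigma^0_2$. The first-order part of $\mathsf{RT}^2_2$ is therefore exactly $\mathsf{B}\Sigma_2$, which answers a question of Cholak, Jockusch and Slaman. The same holds when the pigeonhole principle for trees $\mathsf{TT}^1$ is added.

**(T.2)** Normann and Sanders ask about the nonstandard counterpart of $\mathsf{RT}^2_2$. We show that it has a normal form whose realisers are not computable in any type two functional. Nevertheless, adding it and nonstandard compactness to the system in (T.1) yields no new first-order theorems.

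## 1. Introduction

We calibrate the first-order strength of Ramsey's theorem for pairs and of its nonstandard counterpart. Our starting point is the work of Normann and Sanders [NS] on the nonstandard compactness of Cantor space, $\mathsf{STP}$, and its realisers, the special fan functionals $\Theta$. These combine great computational hardness with the modest logical strength of $\mathsf{WKL}_0$.

The first open question in [NS, §7.1] asks what happens when weak König's lemma is replaced by a principle from the Reverse Mathematics zoo, beginning with $\mathsf{RT}^2_2$. An answer requires knowing the strength of $\mathsf{RT}^2_2$ itself, whose first-order part has been a central problem of the field since [CJS]; see also [Mo].

**Topic (T.1).** Our main result is the following.

**Theorem 1.1.** *The system $\mathsf{WKL}_0+\mathsf{RT}^2_2+\mathsf{TT}^1$ is $\Pi^1_1$-conservative over $\mathsf{RCA}_0+\mathsf{B}\Sigma^0_2$. Over $\mathsf{RCA}_0$, each of $\mathsf{RT}^2_2$ and $\mathsf{TT}^1$ has first-order part exactly $\mathsf{B}\Sigma_2$.*

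Hirst [Hi] showed that $\mathsf{RT}^2_2$ implies $\mathsf{B}\Sigma^0_2$. Cholak, Jockusch and Slaman [CJS] proved $\Pi^1_1$-conservation over $\mathsf{I}\Sigma^0_2$ and asked whether $\mathsf{B}\Sigma^0_2$ suffices. Chong, Slaman and Yang obtained this for the weaker principles $\mathsf{COH}$, $\mathsf{ADS}$ and $\mathsf{CAC}$ [CSY1], and showed that $\mathsf{RT}^2_2$ does not imply $\mathsf{I}\Sigma^0_2$ [CSY3]. Patey and Yokoyama [PY] proved conservation for $\forall\Pi^0_3$-sentences, and in [FKWY] the full problem is reduced to $\forall\Pi^0_5$-sentences.

The strongest earlier results known to us are due to Le Houérou, Patey and Yokoyama. They prove $\forall\Pi^0_4$-conservation over $\mathsf{B}\Sigma^0_2$ [LPY2], and $\Pi^1_1$-conservation once the well-foundedness of $\varepsilon_0$ is added to both sides [LPY1]. For $\mathsf{TT}^1$, which $\mathsf{RCA}_0+\mathsf{B}\Sigma^0_2$ does not prove [CGM], $\Pi^1_1$-conservation was known over $\mathsf{B}\Sigma^0_2$ together with the principle $\mathsf{P}\Sigma^0_1$ [CLWY2].

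The frame of our proof is known. We control the jump of a solution as in [CJS], decide blocks of formulas along a cut as in [CSY1, CSY2], and keep all jumps in a model of $\mathsf{WKL}_0^*$ as in [Be, FKWY, LPY1].

The obstacle has been to decide a single block of nonstandard size. Seetapun's method [SS] produces a tree of bounded height whose branching is not known in advance. The finiteness of such trees is equivalent to the well-foundedness of $\omega^\omega$ [KY], which $\mathsf{B}\Sigma^0_2$ does not prove. Our new ingredients, Lemmas 3.2 and 3.3, decide a block using only $\Sigma^0_1$-induction.

**Topic (T.2).** The nonstandard counterpart $\mathsf{RT}_{\mathrm{ns}}$ says that every colouring of pairs, standard or not, has a standard homogeneous set. It gives rise to *Ramsey fan functionals*, which no type two functional computes. By Theorem 1.1, these functionals and $\mathsf{RT}_{\mathrm{ns}}$ add no first-order strength beyond $\mathsf{B}\Sigma_2$, even in the presence of $\Theta$ and $\mathsf{STP}$.

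Section 2 provides background, and Section 3 contains the two new lemmas. We prove Theorem 1.1 in Section 4 and turn to Nonstandard Analysis in Section 5. Section 6 lists open questions and summarises the results.

## 2. Background: weak base theories and low sets

### 2.1. Fragments of second-order arithmetic

We refer to [Si, HP] for the usual systems. The principle $\mathsf{RT}^n_k$ says that every $k$-colouring of the $n$-element sets has an infinite homogeneous set. The principle $\mathsf{TT}^1$ says that for every $k$, every $f:2^{<\mathbb N}\to k$ is constant on a subset order-isomorphic to $2^{<\mathbb N}$.

The system $\mathsf{RCA}_0^*$ has exponentiation, $\Delta^0_1$-comprehension and $\Delta^0_0$-induction. Adding weak König's lemma gives $\mathsf{WKL}_0^*$. We use the following published facts.

- **(F1)** $\mathsf{RCA}^*_0$ proves $\mathsf B\Sigma^0_1$, and that initial segments of sets are coded. Every countable model of $\mathsf{RCA}^*_0$ extends to a countable model of $\mathsf{WKL}^*_0$ with the same numbers [SiSm].
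- **(F2)** If $(M,S)\models\mathsf{RCA}_0+\mathsf B\Sigma^0_2$ and $C\in S$, then the $\Delta^0_2(C)$-definable subsets of $M$ form a model of $\mathsf{RCA}^*_0$; see [Be, FKWY].
- **(F3)** Over $\mathsf{RCA}_0$, the principle $\mathsf B\Sigma^0_2$ is equivalent to $(\forall k)\mathsf{RT}^1_k$ and follows from $\mathsf{RT}^2_2$ [Hi].
- **(F4)** $\mathsf{RCA}_0$ proves strong $\Sigma^0_1$-bounding: among finitely many $\Sigma^0_1$-statements, the true ones have witnesses below a common bound [HP, I.2].

Trees of sequences with an elementary bound on their entries are treated as binary trees, by writing each entry in a block of bits.

### 2.2. Low sets

Here and in Sections 4.1 and 4.2, we fix a countable model $(M,\mathcal N)$ of $\mathsf{WKL}_0^*$. Numbers are elements of $M$, *finite* means coded in $M$, and *infinite* means unbounded in $M$. We write $\Delta^0_1(C)$ for the family of sets that are $\Delta^0_1$-definable from $C$ and number parameters.

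Fix the usual elementary predicate $\mathrm{Halt}(e,\sigma)$, which says that machine $e$ halts within $|\sigma|$ steps on oracle $\sigma$. The jump $X'=\{e:(\exists s)\mathrm{Halt}(e,X{\restriction} s)\}$ is a universal $\Sigma^0_1(X)$-set. When a set $C$ is understood, put
$$J_a(\sigma)=\{e<a:\mathrm{Halt}(e,\sigma\oplus (C{\restriction}|\sigma|))\}.$$
This set grows as $\sigma$ is extended, and for $X,C\in\mathcal N$ we have
$$(X\oplus C)'\cap[0,a)=\textstyle\bigcup_s J_a(X{\restriction} s).\tag{2.1}$$

**Definition 2.1.** A set $X$ is *low* if both $X$ and $X'$ belong to $\mathcal N$.

**Lemma 2.2.** *Let $C$ be low. Then every $\Sigma^0_1(C)$-relation is in $\mathcal N$, every set in $\Delta^0_1(C)$ is low, and $(M,\Delta^0_1(C))\models\mathsf{RCA}_0+\mathsf B\Sigma^0_2$.*

*Proof.* Every $\Sigma^0_1(C)$-relation reduces to $C'$ by an elementary function, so it lies in $\mathcal N$ and satisfies induction. Every $\Sigma^0_2(C)$-relation is therefore $\Sigma^0_1$ over $\mathcal N$, and satisfies bounding by (F1). Finally, a relation that is $\Sigma^0_1$ in a member of $\Delta^0_1(C)$ is $\Sigma^0_1(C)$. ∎

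Next is a form of the low basis theorem, essentially due to Hájek [Ha].

**Lemma 2.3.** *If $C$ is low, then every infinite binary tree $T\in\Delta^0_1(C)$ has a path $W$ with $W\oplus C$ low.*

*Proof.* For a binary string $\rho$, let $T_\rho$ be the tree of all $\sigma\in T$ such that $\rho(e)=1$ for every $e\in J_{|\rho|}(\sigma)$. The relation "$T_\rho$ is infinite" is $\Pi^0_1(C)$, hence in $\mathcal N$. It holds when $\rho$ consists of ones.

Let $\rho_a$ be the lexicographically least string of length $a$ satisfying this relation. The relation is preserved under taking initial segments and under appending ones. So the $\rho_a$ are the initial segments of a single set $J\in\mathcal N$.

The tree $\{\sigma:\sigma\in T_{\rho_{|\sigma|}}\}$ is infinite and lies in $\mathcal N$. It has a path $W\in\mathcal N$, which is a path through every $T_{\rho_a}$.

If $J(e)=0$, then $e\notin(W\oplus C)'$. If $J(e)=1$, then $T_{\rho_e*0}$ is finite, so $W$ leaves it while staying in $T_{\rho_e}$. This means that $e\in(W\oplus C)'$. Hence $(W\oplus C)'=J$. ∎

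Primitive recursion may fail in $\mathcal N$. The following lemma replaces it.

**Lemma 2.4.** *Let $D\in \mathcal N$, let $R:D\to D$ be in $\mathcal N$ with $R(x)>x$ for all $x\in D$, and let $x_0\in D$. Let the orbit $O$ consist of the last entries of all finite sequences $x_0,R(x_0),R(R(x_0)),\dots$. Then $O\in\mathcal N$, the set $O$ is infinite, and $R$ sends each element of $O$ to the next one.*

*Proof.* Such a sequence is increasing, so its code is bounded by an elementary function of its last entry. Hence $O\in\mathcal N$. By $\Delta^0_0$-induction, any two such sequences agree on their common length. If $O$ were bounded, it would have a largest element, which is impossible because $O$ is closed under $R$. ∎

## 3. Deciding a block of formulas with $\Sigma^0_1$-induction

Throughout this section we work in $\mathsf{RCA}_0$. Both lemmas concern a function $\varphi$ with values in $\{0,\dots,a\}$. In the applications, $\varphi$ essentially counts how many machines from a fixed block have halted on a finite oracle. We want a finite object whose value cannot be increased further. The difficulty is that this object must lie inside a set which may not be used in $\Sigma^0_1$-induction.

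### 3.1. Partitions

Let $\varphi$ map finite sets to $\{0,\dots,a\}$.

**Definition 3.1.** Let $\mathcal F$ be a finite family of finite sets, let $E,F,Z$ be finite sets, and let $r\geq1$.

- $E$ *improves* $F$ if all elements of $E$ exceed all elements of $F$ and $\varphi(F\cup E)>\varphi(F)$.
- $Z$ is *rich for* $\mathcal F$ if every $F\in\mathcal F$ is improved by some $E\subseteq Z$.
- $Z$ is *$r$-large for* $\mathcal F$ if, whenever $Z$ is a union of $r$ sets, one of them is rich for $\mathcal F$.

Largeness is decidable, and $1$-large means rich. Supersets of rich sets are rich. Two further properties are immediate.

- **(L1)** A set that is $r$-large for $\mathcal F$ is $r'$-large for $\mathcal F'$ whenever $1\le r'\le r$ and $\mathcal F'\subseteq\mathcal F$.
- **(L2)** If a union of $k$ sets is $kr$-large for $\mathcal F$, then one of the $k$ sets is $r$-large for $\mathcal F$.

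**Lemma 3.2** ($\mathsf{RCA}_0$). *Let $k\ge2$, let $F_0,\dots,F_{k-1}$ be finite sets, and let $X$ be any set. There are $b$ and $r\ge1$ such that, for every $h:X\cap[0,b]\to k$, no finite subset of $X$ is $r$-large for*
$$\mathcal F_h=\{F_i\cup E: i<k,\ E\subseteq h^{-1}(i)\}.$$

*Proof.* A *scheme* consists of a finite set $T\subseteq k^{<\mathbb N}$ closed under initial segments, possibly empty, and finite sets $Z_\tau\subseteq X$ for $\tau\in T$. For any string $\tau$ whose proper initial segments lie in $T$, put
$$\mathcal F_\tau=\Big\{F_i\cup E: i<k,\ E\subseteq\bigcup\{Z_{\tau\restriction j}: j<|\tau|,\ \tau(j)=i\}\Big\}.$$
The scheme is *$s$-good* if $Z_\tau$ is $s$-large for $\mathcal F_\tau$ for every $\tau\in T$.

First of all, a $1$-good scheme has fewer than $N:=k^{ka}$ nodes. To see this, fix $\tau\in T$ and let $\tau^+=\tau*0$. Start with $H_i=F_i$ for $i<k$, and carry out the following step for $j=0,\dots,|\tau|$.

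At the start of step $j$, every $H_i$ is $F_i$ together with a subset of $\bigcup\{Z_{\tau\restriction j'}:j'<j,\ \tau(j')=i\}$. In particular $H_i\in\mathcal F_{\tau\restriction j}$. For $i=\tau^+(j)$, use richness to choose $E\subseteq Z_{\tau\restriction j}$ improving $H_i$, and replace $H_i$ by $H_i\cup E$.

Every step increases $\sum_{i<k}\varphi(H_i)$, which never exceeds $ka$. So $|\tau|<ka$, and $|T|<N$ follows.

Secondly, consider the following $\Sigma^0_1$-statement about $m\le N$:
$$\text{there is a }k^{N-m}\text{-good scheme with exactly }m\text{ nodes.}\tag{3.1}$$
It holds for $m=0$ and fails for $m=N$. By $\Sigma^0_1$-induction, it holds for some $m<N$ and fails for $m+1$. Fix a scheme as in (3.1) for this $m$. Let $b$ bound all its sets $Z_\tau$, and put $r=k^{N-m-1}$. The scheme is thus $kr$-good.

Thirdly, let $h$ be given. We walk up $T$, starting from the empty string. At a node $\sigma\in T$, use (L2) to choose $i<k$ such that $Z_\sigma\cap h^{-1}(i)$ is $r$-large for $\mathcal F_\sigma$, and move to $\sigma*i$. Let $\tau$ be the first string reached that is not in $T$. Shrink the sets along the walk by putting
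$$Z'_{\tau\restriction j}=Z_{\tau\restriction j}\cap h^{-1}(\tau(j))\qquad(j<|\tau|),$$
and put $Z'_\sigma=Z_\sigma$ for all other $\sigma\in T$.

The families $\mathcal F'_\sigma$ of the new scheme satisfy $\mathcal F'_\sigma\subseteq\mathcal F_\sigma$. So the new scheme is $r$-good by (L1). Moreover, $\mathcal F'_\tau\subseteq\mathcal F_h$ by the choice of the sets $Z'_{\tau\restriction j}$.

Suppose that some finite $Z\subseteq X$ were $r$-large for $\mathcal F_h$. Adding the node $\tau$ with $Z'_\tau=Z$ would give an $r$-good scheme with $m+1$ nodes. This contradicts the failure of (3.1) for $m+1$. ∎

In Seetapun's tree, a node has one successor for each partition of a set that is yet to be found. In a scheme it has only $k$ successors, because we discard part of the set and keep an entire colour class. Each new node costs a factor $k$ in largeness. This cost can be paid in advance, since the number of nodes is bounded in advance.

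### 3.2. Sets of positive measure

For $R\subseteq2^t$ and $n\le t$, let $R{\restriction} n$ be the set of initial segments of length $n$ of members of $R$. We identify $R$ with the clopen set it generates, and write $[\lambda]$ for the cylinder of $\lambda$. All measures $\mu$ below are measures of clopen sets, so they are computed by counting.

Fix a rational $\varepsilon\in(0,1]$. A set $P\subseteq 2^t$ is *thick above* $L\subseteq2^n$ if $\mu(P\cap[\lambda])\ge\varepsilon4^{-n}$ for every $\lambda\in L$.

**Lemma 3.3** ($\mathsf{RCA}_0$). *Fix $n$. Let $\varphi$ assign a value in $\{0,\dots,a\}$ to each nonempty $R\subseteq2^t$ with $t\ge n$, and assume that $\varphi(R{\restriction} t')\le\varphi(R)$ for $n\le t'\le t$. Then there is $b>n$ with the following property.*

*Let $L_0\subseteq2^n$ be nonempty, let $t\ge b$, and let $P\subseteq2^t$ be thick above $L_0$. Then there are $L\subseteq2^b$ with $L{\restriction} n=L_0$, and $P'\subseteq P$ thick above $L$, such that $\varphi(R)\le\varphi(L)$ for all $R\subseteq P'$ with $R{\restriction} b=L$.*

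*Proof.* Put $\gamma=(\varepsilon4^{-n})^{2^n}/(2a+2)$, and $\delta_j=\gamma^{a+1-j}$ for $j\le a+1$. The next three definitions are relative to a nonempty $L_0\subseteq2^n$.

- The *box* of $B\subseteq2^t$ is $B^\times=\prod_{\lambda\in L_0}(B\cap[\lambda])$. It lies in the $|L_0|$-th power of Cantor space, whose product measure we also write $\mu$.
- The set $B$ is *$j$-free* if no $R\subseteq B$ satisfies both $R{\restriction} n=L_0$ and $\varphi(R)\ge j$.
- A *$(j,r)$-family at level $t$* is a list of $r$ many $j$-free subsets of $2^t$ whose boxes have a union of measure at least $r\delta_j$. Necessarily $r\le1/\delta_j$.

Restricting $B$ to a level $t'\in[n,t]$ can only enlarge its box. It also preserves $j$-freeness, by the monotonicity of $\varphi$. So a $(j,r)$-family at level $t$ restricts to one at level $t'$.

By (F4), choose $b>n$ such that $2^{n-b}\le\delta_0$ and, for all $L_0$, $j\le a$ and $r$, if there is a $(j,r)$-family at level $b$ then there is one at every level $t\ge b$.

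Now let $L_0$, $t$ and $P$ be given. For $j\le a$, let $r_j$ be maximal such that there is a $(j,r_j)$-family at level $b$. Choose a $(j,r_j)$-family at level $t$, and let $W_j$ be the union of its boxes. For $j=a+1$, use the family consisting of the single set $2^t$, which is $(a+1)$-free. Then $P^\times\subseteq W_{a+1}$. Also $W_0=\emptyset$, because $0$-free sets have empty boxes.

For $j\le a$ and every $j$-free $D\subseteq2^b$ we have
$$\mu(D^\times\setminus W_j)<\delta_j.\tag{3.2}$$
Otherwise $D$, together with the restrictions to level $b$ of the $j$-th family, would be a $(j,r_j+1)$-family at level $b$.

Thickness gives $\mu(P^\times)\ge(2a+2)\gamma$. So for some $j\le a$, the set $P^\times\cap W_{j+1}\setminus W_j$ has measure at least $2\gamma$. The $(j+1)$-th family has at most $1/\delta_{j+1}$ members. For one of them, say $B$, the set $P'=P\cap B$ therefore satisfies
$$\mu((P')^\times\setminus W_j)\ge2\gamma\delta_{j+1}=2\delta_j.$$

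Let $D=\{\sigma\in2^b:\mu(P'\cap[\sigma])\ge\varepsilon4^{-b}\}$. Then $\mu(P'\setminus D)\le2^{-b}$, and hence $\mu((P')^\times\setminus D^\times)\le2^{n-b}\le\delta_j$. Thus $\mu(D^\times\setminus W_j)\ge\delta_j$. By (3.2), the set $D$ is not $j$-free.

Choose $L\subseteq D$ with $L{\restriction} n=L_0$ and $\varphi(L)\ge j$. Then $P'$ is thick above $L$. Since $B$ is $(j+1)$-free, every $R\subseteq P'$ with $R{\restriction} b=L$ satisfies $\varphi(R)\le j\le\varphi(L)$. ∎

## 4. The first-order strength of Ramsey's theorem

We now show that low instances have low solutions, and derive Theorem 1.1.

### 4.1. Low homogeneous sets

**Theorem 4.1.** *Let $C$ be low, let $k\ge2$ be such that $(M,\mathcal N)\models\mathsf{RT}^1_k$, and let $c:[M]^2\to k$ be in $\Delta^0_1(C)$. Then $c$ has an infinite homogeneous set $H$ such that $H\oplus C$ is low.*

*Proof.* For finite $F$, let $\chi_F$ be its characteristic string of length $\max F+1$, with $\chi_\emptyset$ empty. Define
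$$\varphi_a(F)=|J_a(\chi_F)|+\begin{cases}1&\text{if $F$ has an element}\ge a,\\0&\text{otherwise.}\end{cases}$$
We have $\varphi_a\le a+1$, and neither summand decreases under end-extensions of $F$.

*Step 1: preparing all partitions in advance.* We define functions $g_n:M\to[0,n+k)$ for $n\in M$. For a finite sequence $v$, they determine the set
$$X_v=\{y\ge|v|: g_m(y)=v(m)\text{ for all }m<|v|\}.$$

For even $n=2x$, we require that $g_n(y)=c(x,y)$ if $y>x$, and $g_n(y)=0$ otherwise.

Odd numbers code *tasks* $(v,\mathcal F,a,r)$, where $\mathcal F$ is a finite family of finite sets and $r\ge1$. Every task has a code $n$, and $|v|,r\le n$. A function $f:[0,t)\to r$ *solves the task up to $t$* if none of the sets $X_v\cap f^{-1}(l)$, for $l<r$, is rich for $\mathcal F$ with respect to $\varphi_a$. Restrictions of solutions are solutions. If $n$ codes a task, we require for every $t$ that
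$$\text{if the task can be solved up to $t$, then $g_n{\restriction} t$ solves it up to $t$.}\tag{4.1}$$

Requirement (4.1) is a $C$-decidable property of the values $g_m(y)$ with $m\le n$ and $y<t$. For each $t$, all requirements with $n<t$ can be met up to $t$ by recursion on $n$. For a task, take a solution up to the largest possible $t'\le t$, if there is one, and pad it with zeros.

The requirements thus define an infinite bounded tree in $\Delta^0_1(C)$. By Lemma 2.3, there is $g=(g_n)_{n\in M}$ meeting all of them, with $g\oplus C$ low.

*Step 2: the reservoirs.* The set $\{v:X_v\ne\emptyset\}$ is a bounded tree, and it lies in $\mathcal N$ by Lemma 2.2. It is infinite, since $n\in X_v$ for $v=(g_m(n))_{m<n}$. Let $u\in\mathcal N$ be a path, and write $X_n=X_{u\restriction n}$.

The sets $X_n$ are nonempty and decreasing, with $\min X_n\ge n$. Each of them belongs to $\Delta^0_1(g)$. Put $A(x)=u(2x)$. Then $A\in\mathcal N$ takes values below $k$, and
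$$c(x,y)=A(x)\quad\text{whenever }n>2x\text{ and }y\in X_n.\tag{4.2}$$

*Step 3: deciding a block.* A *condition* is a tuple $p=(n,F_0,\dots,F_{k-1})$ of a number and finite sets, such that $A(x)=i$ and $2x<n$ for all $i<k$ and $x\in F_i$. A condition $q=(n',F'_0,\dots,F'_{k-1})$ is an *$i$-successor* of $p$ if:

1. $n'>n$;
2. $F'_i=F_i\cup E$ for some $E\subseteq X_n$, and $F'_j=F_j$ for $j\ne i$;
3. no finite subset of $X_{n'}$ improves $F'_i$ with respect to $\varphi_n$.

Clause 3 is $\Pi^0_1(g\oplus C)$ in the number parameter $u{\restriction} n'$. Hence the successor relation lies in $\mathcal N$.

We claim that every condition $p$ has successors with arbitrarily large $n'$. Apply Lemma 3.2 in the model $(M,\Delta^0_1(g\oplus C))$ to $\varphi_n$, $X_n$ and $F_0,\dots,F_{k-1}$. This yields $b$ and $r$. Let $h$ be the restriction of $A$ to $X_n\cap[0,b]$. It is a finite function because $A\in\mathcal N$.

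No finite subset of $X_n$ is $r$-large for $\mathcal F_h$. This says that the task $(u{\restriction} n,\mathcal F_h,n,r)$ can be solved up to every $t$. Let $m\ge n$ be its code. Then
$$X_{m+1}\subseteq X_n\cap g_m^{-1}(u(m)),$$
and $u(m)<r$ because $X_{m+1}$ is nonempty. By (4.1), no finite subset of $X_{m+1}$ is rich for $\mathcal F_h$.

By $\Sigma^0_1$-bounding, some $F\in\mathcal F_h$ is improved by no finite subset of $X_{m+1}$. Write $F=F_i\cup E$ with $E\subseteq h^{-1}(i)$. Replacing $F_i$ by $F$, and $n$ by any $n'>\max(m,2b)$, gives an $i$-successor of $p$. This proves the claim.

*Step 4: the construction.* Identify conditions with their codes. Let $R(p)$ be the least successor of $p$ whose code exceeds $p$. Let the *side* of $p$ be the least $i$ such that $R(p)$ is an $i$-successor of $p$. Both functions lie in $\mathcal N$. Let $O$ be the orbit of $(0,\emptyset,\dots,\emptyset)$ under $R$, as in Lemma 2.4.

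Conditions with bounded first coordinate have bounded codes. So for each $x$ there is a first condition $p_x\in O$ whose first coordinate exceeds $x$. By $\mathsf{RT}^1_k$ in $\mathcal N$, fix $i<k$ which is the side of $p_x$ for infinitely many $x$.

Let $G$ be the union of the sets $F_i$ of the conditions in $O$. By $\Delta^0_0$-induction along $O$, every $(n,F_0,\dots,F_{k-1})\in O$ satisfies
$$G\cap[0,n)=F_i\quad\text{and}\quad G\setminus[0,n)\subseteq X_n.\tag{4.3}$$
In particular, $G\in\mathcal N$.

Let $p\in O$ have side $i$ and first coordinate $n$, and write $R(p)=(n',F'_0,\dots,F'_{k-1})$. For $y\in X_{n'}$, the set $\{y\}$ does not improve $F'_i$. So $F'_i$ already has an element $\ge n$. As $n$ can be arbitrarily large, $G$ is infinite.

By (4.3), every sufficiently long initial segment of $G$ has the form $F'_i\cup E$ with $E\subseteq X_{n'}$. Clause 3 and (2.1) now yield
$$(G\oplus C)'\cap[0,n)=J_n(\chi_{F'_i}).$$
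To decide whether $e\in(G\oplus C)'$, it suffices to search $O$ for a condition of side $i$ with $n>e$. The jump is therefore $\Delta^0_1$ over $\mathcal N$, and $G\oplus C$ is low.

*Step 5: thinning out.* By (4.2) and (4.3), for every finite $F\subseteq G$, all sufficiently large $y\in G$ satisfy $c(x,y)=i$ for all $x\in F$. In the model $(M,\Delta^0_1(G\oplus C))$ of $\mathsf{RCA}_0$, define an increasing sequence by primitive recursion. At each step take the least larger element of $G$ that has colour $i$ with all earlier terms. The range $H$ is infinite and homogeneous, and $H\oplus C$ is low by Lemma 2.2. ∎

### 4.2. Low perfect trees

A binary tree is *perfect* if it is nonempty and every node has two incomparable extensions in it. Perfect subtrees of trees of positive measure are studied in [CLWY1].

**Theorem 4.2.** *Let $C$ be low and let $\varepsilon\in(0,1]$ be rational. Let $K\in\mathcal N$ be a binary tree with $\mu(K\cap2^t)\ge\varepsilon$ for all $t$. Then $K$ has a perfect subtree $Q$ such that $Q\oplus C$ is low.*

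*Proof.* Number the binary strings in length-lexicographic order. For nonempty $R\subseteq2^t$, let $\xi_R$ be the characteristic string, of length $2^{t+1}-1$, of the tree generated by $R$. Note that $\xi_{R\restriction t'}$ is an initial segment of $\xi_R$.

For $n\le t$, put $s_n(R)=1$ if every member of $R{\restriction} n$ has at least two extensions in $R$, and $s_n(R)=0$ otherwise. Define
$$\varphi_n(R)=|J_n(\xi_R)|+s_n(R).$$
Both summands are monotone in the sense of Lemma 3.3.

Apply that lemma to $n$ and $\varphi_n$ in $(M,\Delta^0_1(C))$, and let $\beta(n)$ be the least suitable $b$. Being suitable is a $\Pi^0_1(C)$-property of $(n,b)$, so $\beta\in\mathcal N$. Let $O=\{0=n_0<n_1<\cdots\}$ be the orbit of $0$ under $\beta$.

Call a nonempty $R\subseteq K\cap2^t$ *acceptable* if, for all $n\in O$ with $\beta(n)\le t$,
$$s_n(R{\restriction}\beta(n))=1\quad\text{and}\quad J_n(\xi_R)=J_n(\xi_{R\restriction\beta(n)}).\tag{4.4}$$
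Restrictions of acceptable sets are acceptable. We claim that acceptable sets exist at every level $t$.

Choose $n_l\in O$ with $n_l\ge t$, and then $t^*\ge n_l$ with $\varepsilon4^{-n_l}2^{t^*}\ge2$. The set $P_0=K\cap2^{t^*}$ is thick above $L_0=\{\langle\rangle\}$. Apply Lemma 3.3 successively at $n_0,\dots,n_{l-1}$. This is a bounded recursion on subsets of $2^{\le t^*}$. It produces sets $L_j\subseteq2^{n_j}$ and $P_0\supseteq\dots\supseteq P_l$, with $P_j$ thick above $L_j$ and $L_{j+1}{\restriction} n_j=L_j$.

Put $R=\{\sigma\in P_l:\sigma{\restriction} n_l\in L_l\}$. By thickness, every member of $L_l$ has at least two extensions in $R$. Hence $R{\restriction} n_j=L_j$ and $s_{n_j}(R)=1$ for all $j\le l$.

For $j<l$ we have $R\subseteq P_{j+1}$, so Lemma 3.3 gives $\varphi_{n_j}(R)\le\varphi_{n_j}(L_{j+1})$. By monotonicity, both summands of $\varphi_{n_j}$ agree on $R$ and $L_{j+1}$. This is (4.4) for $n=n_j$. Thus $R{\restriction} t$ is acceptable, which proves the claim.

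The initial segments of the strings $\xi_R$, for acceptable $R$, therefore form an infinite binary tree in $\mathcal N$. A path through it codes a subtree $Q\in\mathcal N$ of $K$, all of whose levels are acceptable. The first part of (4.4) shows that $Q$ is perfect. The second part shows that
$$(Q\oplus C)'\cap[0,n)=J_n(\xi_{Q\cap2^{\beta(n)}})\qquad(n\in O).$$
Since $O\in\mathcal N$ is infinite, $Q\oplus C$ is low. ∎

**Corollary 4.3.** *Let $C$ be low, let $k\in M$, and let $f:2^{<M}\to k$ be in $\Delta^0_1(C)$. Then $f$ is constant on a copy $H$ of $2^{<M}$ such that $H\oplus C$ is low.*

*Proof.* At each level, some colour has measure at least $1/k$. By Lemma 2.2 and (F3), one colour $i$ does so at infinitely many levels. For $t\ge n$, let $V_n^t$ be the set of strings of length $t$ that have an initial segment of colour $i$ and of length at least $n$. As clopen sets, the $V_n^t$ increase with $t$. Put $\eta_n=2^{-n-2}/k$.

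By $\Sigma^0_1$-induction there is a largest $q$ such that $\mu(V^t_n)\ge q\eta_n$ for some $t$. Hence there is $t\ge n$ such that $\mu(V^{t'}_n\setminus V^t_n)\le\eta_n$ for all $t'\ge t$. This property is $\Pi^0_1(C)$. The least such $t=t(n)$ is therefore given by a function in $\mathcal N$, and the following tree lies in $\mathcal N$:
$$K=\{\sigma:\sigma{\restriction} t(n)\in V_n^{t(n)}\text{ for all }n\text{ with }t(n)\le|\sigma|\}.$$

Let $t'$ be a level at which colour $i$ has measure at least $1/k$. A string of length $t'$ and colour $i$ lies in $V_n^{t'}$ for all $n\le t'$. The strings of this kind that are outside $K$ thus have measure at most $\sum_n\eta_n\le1/(2k)$. So $\mu(K\cap2^{t'})\ge1/(2k)$. As $t'$ can be arbitrarily large, the same bound holds at every level.

Let $Q\subseteq K$ be given by Theorem 4.2. Every $\sigma\in Q$ extends in $Q$ to level $t(|\sigma|)$, and so has an extension in $Q$ of colour $i$. Since $Q$ is perfect, $\sigma$ has two incomparable such extensions. Primitive recursion in $(M,\Delta^0_1(Q\oplus C))$ now produces the required copy. ∎

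### 4.3. Conservation

**Theorem 4.4.** *Let $(M,\mathcal N)$ be a countable model of $\mathsf{WKL}^*_0$ and let $C$ be low. There is a family $S$ of low sets with $C\in S$ such that:*

1. *$(M,S)\models\mathsf{WKL}_0+\mathsf B\Sigma^0_2+\mathsf{RT}^2_2+\mathsf{TT}^1$;*
2. *$(M,S)\models\mathsf{RT}^2_k$ for every $k\ge 2$ such that $(M,\mathcal N)\models\mathsf{RT}^1_k$;*
3. *every binary tree of positive measure in $\mathcal N$ has a perfect subtree in $S$.*

*Proof.* We build low sets $C=C_0,C_1,\dots$, indexed by the standard natural numbers. Each $C_{j+1}$ is the join of $C_j$ with a solution to one instance. The instance is a tree of positive measure in $\mathcal N$, or an instance in $\Delta^0_1(C_j)$ of weak König's lemma, of $\mathsf{TT}^1$, or of $\mathsf{RT}^2_k$ with $k$ as in item 2. Lemma 2.3, Theorems 4.1 and 4.2, and Corollary 4.3 keep $C_{j+1}$ low.

By countability we can arrange that every instance is eventually treated. Put $S=\bigcup_j\Delta^0_1(C_j)$. A formula has only finitely many parameters, so $(M,S)\models\mathsf{RCA}_0+\mathsf B\Sigma^0_2$ by Lemma 2.2. Finally, $k=2$ is always covered by item 2. ∎

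*Proof of Theorem 1.1.* Suppose that $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$ does not prove $(\forall X)\theta(X)$, where $\theta$ is arithmetical. Take a countable model $(M,S_0)$ of this system and $C\in S_0$ with $\neg\theta(C)$.

By (F1) and (F2), there is a countable model $(M,\mathcal N)$ of $\mathsf{WKL}^*_0$ containing all $\Delta^0_2(C)$-definable sets. In particular, $C$ is low. Theorem 4.4 gives a model $(M,S)$ of $\mathsf{WKL}_0+\mathsf{RT}^2_2+\mathsf{TT}^1$ containing $C$. In this model $\theta(C)$ still fails, which proves conservation.

If $M\models\mathsf B\Sigma_2$, then its $\Delta_1$-definable sets form a model of $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$. So the first-order consequences of our system follow from $\mathsf B\Sigma_2$. Conversely, both $\mathsf{RT}^2_2$ and $\mathsf{TT}^1$ imply $\mathsf B\Sigma^0_2$ by (F3). ∎

**Remark 4.5.** Every set that is $\Delta^0_2$ over $S$ lies in $\mathcal N$. By item 3 of Theorem 4.4, we may therefore add to Theorem 1.1 the statement that every $\Delta^0_2$-tree of positive measure has a perfect subtree. This implies the principle $2\text{-}\mathsf{WWKL}$, which appears in question (iii) of [NS, §7.1].

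Taking $\mathcal N$ to satisfy $\mathsf I\Sigma^0_1$, or $\mathsf B\Sigma^0_2$, recovers respectively the conservation theorem of [CJS], and that of Slaman and Yokoyama [SY] for $(\forall k)\mathsf{RT}^2_k$ over $\mathsf B\Sigma^0_3$.

## 5. From Reverse Mathematics to Nonstandard Analysis

We use the systems $\mathsf P$, $\mathsf P_0$ and $\mathsf{RCA}_0^\omega$, and the formula $\mathsf{SFF}(\Theta)$, from [NS, §§2–3]. As in that paper, we use freely that the entries of a standard finite sequence are standard.

### 5.1. The nonstandard counterpart of Ramsey's theorem

A function $h^1$ represents the infinite set enumerated by $\hat h(n)=n+h(0)+\dots+h(n)$. Let $\mathrm{Hom}(c,h,m)$ say that $c$ is constant on the pairs from $\{\hat h(0),\dots,\hat h(m-1)\}$. Define
$$(\forall c\le_11)(\exists^{\mathrm{st}}h^1)(\forall^{\mathrm{st}}m^0)\,\mathrm{Hom}(c,h,m).\tag{$\mathsf{RT}_{\mathrm{ns}}$}$$

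**Definition 5.1.** A functional $\Xi^{2\to1^*}$ is a *Ramsey fan functional*, written $\mathsf{RFF}(\Xi)$, if
$$(\forall G^2)(\forall c\le_11)(\exists h\in\Xi(G))\,\mathrm{Hom}(c,h,G(h)).$$

**Theorem 5.2.** *In $\mathsf P_0$, the principle $\mathsf{RT}_{\mathrm{ns}}$ is equivalent to*
$$(\forall^{\mathrm{st}}G^2)(\exists^{\mathrm{st}}w^{1^*})(\forall c\le_11)(\exists h\in w)\,\mathrm{Hom}(c,h,G(h)).\tag{5.1}$$
*In particular, it follows from $(\exists^{\mathrm{st}}\Xi)\mathsf{RFF}(\Xi)$.*

*Proof.* We follow the treatment of $\mathsf{STP}$ in [NS2]. Fix $c$. By $\mathsf{HAC}_{\mathrm{int}}$ and monotonicity in $m$, the formula $(\forall^{\mathrm{st}}h)(\exists^{\mathrm{st}}m)\neg\mathrm{Hom}(c,h,m)$ is equivalent to $(\exists^{\mathrm{st}}G)(\forall^{\mathrm{st}}h)\neg\mathrm{Hom}(c,h,G(h))$.

So $\mathsf{RT}_{\mathrm{ns}}$ is equivalent to $(\forall^{\mathrm{st}}G)(\forall c\le_1 1)(\exists^{\mathrm{st}}h)\mathrm{Hom}(c,h,G(h))$. Idealisation turns this into (5.1), and the converse is immediate. ∎

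**Theorem 5.3.** *No Ramsey fan functional is S1–S9 computable in a functional of type two. Moreover, $\mathsf P+\Pi^1_1\text{-}\mathsf{TRANS}$ does not prove $\mathsf{RT}_{\mathrm{ns}}$.*

*Proof.* We adapt [NS, Theorem 3.7]. Suppose $\Xi$ is computable in $Y^2$, where we may assume that $Y$ computes $\exists^2$. Gandy selection provides a partial $Y$-computable functional that assigns an index $e(h)$ to every $Y$-computable $h$. Let $G$ be total with $G(h)=e(h)+4$ for all such $h$.

The computation of $\Xi(G)$ applies $G$ only to $Y$-computable functions, and its output consists of such functions. Distinct functions in the output have distinct indices. For a random colouring $c$, the probability of $\mathrm{Hom}(c,h,e+4)$ is
$$2^{1-\binom{e+4}{2}}\le2^{-e-5}.$$
These bounds sum to less than $1$. So some $c$ refutes $\mathsf{RFF}(\Xi)$.

A proof of (5.1) from $\Pi^1_1$-$\mathsf{TRANS}$ would, by term extraction as in [NS, Corollary 4.6], compute a Ramsey fan functional from the type two functional $\mu_1$. ∎

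### 5.2. Conservation for the nonstandard counterpart

Write $\mathsf U$ for the second-order sentence $\mathsf{WKL}\wedge\mathsf{RT}^2_2\wedge\mathsf{TT}^1$.

**Theorem 5.4.** *The following systems are $\Pi^1_1$-conservative extensions of $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$:*

1. $\mathsf{RCA}^\omega_0+\mathsf U+(\exists\Theta)\mathsf{SFF}(\Theta)+(\exists\Xi)\mathsf{RFF}(\Xi)$;
2. $\mathsf P_0+\mathsf U+\mathsf{STP}+\mathsf{RT}_{\mathrm{ns}}$, *for internal sentences.*

*Proof.* Suppose that system 2 proves an internal second-order sentence $\psi$. By Theorem 5.2 and [NS, Theorem 4.3], the system $\mathsf P_0+\mathsf U$ proves
$$(\forall^{\mathrm{st}}\Theta,\Xi)\big(\mathsf{SFF}(\Theta)\wedge\mathsf{RFF}(\Xi)\to\psi\big).$$
By term extraction [NS, Corollary 2.6], system 1 proves $\psi$.

In view of Theorem 1.1, it now suffices to expand any model $(M,S)$ of $\mathsf{RCA}_0+\mathsf U$ to a model of system 1. The structure $\mathsf{ECF}$ of extensional continuous functionals over $(M,S)$ satisfies $\mathsf{RCA}^\omega_0$ and has the same second-order part [Ko]. It contains a special fan functional by [NS, Corollary 3.5]. It remains to find $\Xi$.

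For a finite sequence $s$, write $s^\circ=s*00\dots$. Call $N$ *sufficient for $G$* if for every colouring $c$ there is $s$ with code below $N$ such that
$$G(s^\circ)\le|s|\quad\text{and}\quad\mathrm{Hom}(c,s^\circ,|s|).\tag{5.2}$$
This property of $N$ is decidable from finitely many values of $G$.

Let $G$ be in $\mathsf{ECF}$ and let $c\in S$. By $\mathsf{RT}^2_2$, some $h\in S$ represents a homogeneous set. By the continuity of $G$, every long enough initial segment $s$ of $h$ satisfies (5.2). Since this holds for every $c\in S$, weak König's lemma shows that some $N$ is sufficient.

Let $\Xi(G)$ list the functions $s^\circ$ with $s$ below the least sufficient $N$. The search for $N$ terminates, is computable in any associate of $G$, and has a result depending only on $G$. So $\Xi$ belongs to $\mathsf{ECF}$, and it satisfies $\mathsf{RFF}(\Xi)$ by (5.2). ∎

There is a similar result for the standard world, in the semantic setting of Keisler [Ke]. There the standard numbers form a cut $I$ of a model $M$. The standard sets form the family $\mathrm{Cod}(M/I)$ of traces on $I$ of $M$-finite sets. Nonstandard compactness then holds by definition, and the counterpart of $\mathsf{RT}^2_2$ says that $(I,\mathrm{Cod}(M/I))\models\mathsf{RT}^2_2$.

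**Corollary 5.5.** *A countable nonstandard model $M$ of arithmetic satisfies $\mathsf B\Sigma_2$ if and only if it is isomorphic to a proper cut $I$ of itself such that $(I,\mathrm{Cod}(M/I))\models\mathsf{WKL}_0+\mathsf{RT}^2_2$.*

*Proof.* If $M\models\mathsf B\Sigma_2$, the proof of Theorem 1.1 expands it to a countable model $(M,S)$ of $\mathsf{WKL}_0+\mathsf{RT}^2_2$. Tanaka's self-embedding theorem [Ta] states that a countable nonstandard model $(M,S)$ of $\mathsf{WKL}_0$ is isomorphic to $(I,\{X\cap I:X\in S\})$ for some proper cut $I$. The latter family is $\mathrm{Cod}(M/I)$. The converse follows from (F3). ∎

## 6. Summary and Future Research

### 6.1. Future research

The following questions are not settled here.

(i) Is the tree version of Ramsey's theorem for *pairs* $\Pi^1_1$-conservative over $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$? A proof might combine Lemmas 3.2 and 3.3.

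(ii) Theorem 5.4 concerns internal sentences. Does it also hold for sentences relativised to "st" in $\mathsf P_0$?

(iii) Does $\mathsf P_0+\mathsf{RT}_{\mathrm{ns}}$ prove $\mathsf{STP}$?

### 6.2. Summary of results

Ramsey's theorem for pairs and the pigeonhole principle for trees both have first-order part $\mathsf B\Sigma_2$. Their combination with weak König's lemma proves no further $\Pi^1_1$-sentences than $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$. This remains true when we add special and Ramsey fan functionals, or the corresponding nonstandard axioms, although no type two functional computes either kind of functional. The gap between computational hardness and logical strength found in [NS] thus persists for Ramsey's theorem, whose first-order strength is now known exactly.
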